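\documentclass[10pt,conference]{IEEEtran}
\usepackage{cite,amsmath,amssymb,algorithmic,algorithm}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Rec}{\mathrm{REC}}

\begin{document}
\title{The Expansion Threshold for Efficient\\ Compressed Sensing and Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sparse signal is determined by its measurements along an expander graph as soon as the expansion coefficient exceeds $\frac12$. Efficient algorithms ask for more: $\frac34$ for greedy recovery, and $\frac23$ for the best methods known. We determine how much expansion efficient recovery needs. For unbalanced graphs the threshold is $\frac23$. Under the randomized exponential time hypothesis, no polynomial time algorithm recovers all $k$-sparse signals at any coefficient below $\frac23$. This holds with $O(k\log n)$ measurements, and even if sets of size $Ck$ expand, for any constant $C$. For graphs of bounded degree the threshold is $\frac12$. At every larger coefficient a deterministic algorithm recovers the signal in $O(k)$ operations. It also decodes binary Tanner codes in linear time under the weakest expansion condition that guarantees linear distance. We further prove that decoding a binary linear code up to half its minimum distance, or up to any fixed fraction of that distance, is NP-hard under randomized reductions. Finally we show that recovery at bounded degree extends to approximately sparse signals and noisy measurements.
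\end{abstract}

\section{Introduction}
In \textit{compressed sensing} a vector $x$ of length $n$, with at most $k$ nonzero entries, must be reconstructed from $m\ll n$ measurements $y=Ax$. The matrix $A$ has to meet two requirements. The measurements must determine $x$, and some efficient algorithm must find it.

For dense matrices one property serves both purposes. If $A$ preserves the Euclidean norm of $Ck$-sparse vectors up to a fixed factor, and $C$ is large in terms of that factor, then linear programming recovers $x$ \cite{CRT,FL}. For adjacency matrices of \textit{expander graphs} the two requirements have not been reconciled. Any expansion coefficient $\delta>\frac12$ gives uniqueness. The algorithms of Sipser and Spielman \cite{SS} and of Xu and Hassibi \cite{XH} need $\frac34$, and Jafarpour, Xu, Hassibi and Calderbank \cite{JXHC} showed that a coefficient above $\frac34$ reduces the number of iterations to $O(k)$. Feldman et al.\ \cite{FMSSW} and Viderman \cite{Vid} lowered the requirement to essentially $\frac23$.

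We settle the range between $\frac12$ and $\frac23$. For the unbalanced graphs of compressed sensing, recovery is intractable throughout this range under a standard hypothesis, although the signal is uniquely and stably determined. For graphs of bounded degree, recovery takes linear time throughout this range.

Section \ref{sec:prev} gives the definitions and the known algorithm above $\frac23$. Section \ref{sec:bdd} shows that uniqueness alone does not make decoding easy, by proving that bounded distance decoding is NP-hard. Section \ref{sec:res} contains the main result, hardness below $\frac23$, followed by the algorithm for bounded degree and a comparison with earlier work. Section \ref{sec:robust} treats noise, and Section \ref{sec:conc} records what is left open.

\section{Previous result: recovery above $\frac23$}
\label{sec:prev}
\subsection{Basic Definitions}
\begin{definition}[Expander Graph]
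Consider a bipartite graph with $n$ variable nodes and $m$ check nodes, in which each variable node has $d$ neighbors. It is a $(K,\delta)$ \textit{expander} if every set $S$ of at most $K$ variable nodes has $|N(S)|\ge\delta d|S|$.
\end{definition}

We identify the graph with its $m\times n$ adjacency matrix $A$, over an arbitrary field. We write $\|z\|_0$ for the number of nonzero entries of $z$, and put
$$\beta=2\delta-1.$$
A \textit{unique neighbor} of $S$ is a check with exactly one neighbor in $S$. Counting edges shows that every $S$ with $|S|\le K$ has at least $\beta d|S|$ of them. Hence
\begin{equation}
\label{eq:l0}
\beta d\,\|z\|_0\le\|Az\|_0\le d\,\|z\|_0\qquad(\|z\|_0\le K).
\end{equation}
Over the reals one also has the RIP-1 property \cite{BGIKS}, \cite[Lemma 1]{JXHC}:
\begin{equation}
\label{eq:l1}
\beta d\,\|z\|_1\le\|Az\|_1\le d\,\|z\|_1\qquad(\|z\|_0\le K).
\end{equation}
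So $Ax$ determines a $k$-sparse $x$ when $\delta>\frac12$ and $K\ge2k$. At $\delta=\frac12$ two columns of $A$ may coincide, and uniqueness fails.

\begin{definition}[Recovery Problem]
Let $\delta>\frac12$ and let $C\ge2$ be an integer. An instance of $\Rec(\delta,C)$ consists of $A$, $k$ and $y$, with the promise that $A$ is a $(Ck,\delta)$ expander and $y=Ax$ for some $k$-sparse $x$. The task is to find $x$.
\end{definition}

\subsection{Recovery Algorithm}
The following is a simplified form of a result of Viderman \cite{Vid}. We recall the argument, which works over every field.

\begin{theorem}[Viderman]
\label{thm:vid}
If $\delta>\frac23$ and $C>1/(3\delta-2)$, then $\Rec(\delta,C)$ is solvable in polynomial time.
\end{theorem}
\begin{IEEEproof}
Let $E$ and $Y$ be the supports of $x$ and $y$. Start with $L=\emptyset$. While some variable outside $L$ has at least $\beta d$ neighbors in $Y\cup N(L)$, add it to $L$. Each step enlarges $N(E\cup L)$ by at most $(1-\beta)d$. If $|E\cup L|$ reached $K=Ck$, expansion would give $\delta K\le k+(1-\beta)K$, contrary to the choice of $C$.

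Every unique neighbor of $E\setminus L$ lies in $Y\cup N(L)$, so the process cannot stop before $E\subseteq L$. By (\ref{eq:l0}) the columns in $L$ are independent, and we solve for $x$.
\end{IEEEproof}

\textbf{Remark:} Below $\frac23$, a third of the neighbors of \textit{every} variable may lie in $Y$, so that $Y$ singles out no candidates. Our hard instances will have this form.

\section{Expander Codes, Uniqueness, and Bounded Distance Decoding}
\label{sec:bdd}
\subsection{Decoding Within Half the Distance}
Over $\F_2$ the kernel of $A$ is an expander code \cite{SS}, the signal is an error pattern, and $y$ is its syndrome. Finding a sparse solution of a linear system is NP-hard over $\F_2$ \cite{BMT} and over the reals \cite{Nat}. These results do not apply once the kernel is promised to contain no nonzero $2k$-sparse vector. With that promise the problem is called \textit{bounded distance decoding}, and its complexity is an old question \cite{Vardy,DMS}. Dumer, Micciancio and Sudan \cite{DMS} proved hardness when the number of errors is any fixed fraction above $\frac12$ of the minimum distance.

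Any hardness result for $\Rec(\delta,C)$ must go below that fraction. We first do so for general binary matrices. The starting point is the weight gap between matrices of rank one and of higher rank, used by Austrin and Khot \cite{AK} and by Bhattiprolu et al.\ \cite{BGLR}. Higher degree linearizations of this kind also appear in \cite{KS}. We show that the gap grows with the degree when the instance has a single solution.

\subsection{A Weight Gap}
Let $\phi$ be a 3-CNF formula in $\nu$ variables with exactly one satisfying assignment $w^*$. Let ${\cal P}_s$ be the space of functions $\F_2^\nu\to\F_2$ of degree at most $s$. It is spanned by the products of $s$ affine functions. For a clause $c$, let $q_c\in{\cal P}_3$ indicate that $c$ is violated. Let ${\cal L}_s$ be the space of linear functionals $\Lambda$ on ${\cal P}_s$ with
$$\Lambda(q_cf)=0\quad\mbox{for all $c$ and all }f\in{\cal P}_{s-3}.$$
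For $s<3$ there is no condition. The evaluation functional $\ev_{w^*}$ belongs to ${\cal L}_s$. We call every other nonzero member \textit{spurious}.

For independent uniform $g_1,\dots,g_s\in{\cal P}_1$ put
$$W_s(\Lambda)=2^s\Pr[\Lambda(g_1\cdots g_s)=1].$$
A nonzero $s$-linear form over $\F_2$ equals $1$ with probability at least $2^{-s}$. So $W_s(\Lambda)\ge1$ for $\Lambda\ne0$. Clearly $W_s(\ev_{w^*})=1$.

\begin{lemma}[weight gap]
\label{lem:gap}
If $s\ge2$ and $\Lambda\in{\cal L}_s$ is spurious, then $W_s(\Lambda)\ge s/2$.
\end{lemma}
\begin{IEEEproof}
The case $s=2$ was just noted. Let $s\ge3$. For $g\in{\cal P}_1$ define $\Lambda_g\in{\cal L}_{s-1}$ by $\Lambda_g(f)=\Lambda(gf)$. Then
$$W_s(\Lambda)=2\,\E_g\,W_{s-1}(\Lambda_g).$$
The map $g\mapsto\Lambda_g$ is linear, of some rank $j\ge1$.

Suppose $j=1$. The kernel of this map is then the kernel of a nonzero functional $\varphi$ on ${\cal P}_1$. By symmetry the nonzero form $\Lambda(g_1\cdots g_s)$ vanishes whenever some $\varphi(g_i)$ does, so it equals $\prod_i\varphi(g_i)$. Choose $g$ with $\varphi(g)=1$. The identity of functions $g^s=g\cdot1^{s-1}$ gives $\varphi(1)=1$. Thus $\varphi$ is evaluation at a point $w$, and $\Lambda=\ev_w$. Since $\Lambda(q_c)=0$ for all $c$, we get $w=w^*$, which was excluded.

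Hence $j\ge2$. The functional $\Lambda_g$ is uniform on a space with $2^j$ elements. One is zero, and at most one is $\ev_{w^*}$. With $B=(s-1)/2\ge1$, induction gives
\begin{align*}
W_s(\Lambda)&\ge2^{1-j}\big(1+(2^j-2)B\big)\\
&=2B-2^{1-j}(2B-1)\ge B+\tfrac12,
\end{align*}
as required.
\end{IEEEproof}

\subsection{Hardness of Bounded Distance Decoding}
\begin{theorem}[Bounded distance decoding]
\label{thm:bdd}
Fix an integer $C\ge2$. Suppose a randomized polynomial time algorithm, given $A$, $k$ and $Ax$, finds $x$ whenever $x\in\F_2^n$ is $k$-sparse and $\ker A$ has minimum distance greater than $Ck$. Then $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}
\begin{IEEEproof}
By Valiant and Vazirani \cite{VV}, it suffices to find $w^*$ in randomized polynomial time for every uniquely satisfiable $\phi$. Put $s=3C+2$ and $\eta=2^{-s-1}/s$. By \cite{NN} we can construct a multiset ${\cal G}\subseteq{\cal P}_1$ of polynomial size on which every nonzero linear functional equals $1$ with probability $\frac12\pm\eta$. Let $n=|{\cal G}|^s$, and for $\Lambda\in{\cal L}_s$ let
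$$z(\Lambda)=\big(\Lambda(g_1\cdots g_s)\big)_{g_1,\dots,g_s\in{\cal G}}\in\F_2^n.$$
Replace the uniform $g_i$ by samples from ${\cal G}$, one at a time. Each replacement changes the probability by at most $\eta$, so
$$\Big|\,\frac{2^s}{n}\|z(\Lambda)\|_0-W_s(\Lambda)\Big|\le\frac12.$$
In particular the linear map $z$ is injective.

Compute a parity check matrix $A$ for the code $\{z(\Lambda):\Lambda\in{\cal L}_s,\ \Lambda(1)=0\}$. Compute also some $\Lambda_0\in{\cal L}_s$ with $\Lambda_0(1)=1$. Both steps are linear algebra in dimension $\nu^{O(s)}$. Put $y=Az(\Lambda_0)$ and $k=\lfloor\frac32\,2^{-s}n\rfloor$.

The vector $x=z(\ev_{w^*})$ is $k$-sparse, and $Ax=y$. Every nonzero codeword comes from a spurious functional, so by Lemma \ref{lem:gap} its weight is at least $\frac{s-1}{2}2^{-s}n>Ck$. The algorithm therefore returns $x$. Inverting $z$ gives $w^*$.
\end{IEEEproof}

\textbf{Remark:} These matrices need not be expanders. Large distance excludes exact linear dependencies among few columns. Expansion must exclude every small set of columns with many overlaps, which calls for a different construction.

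\section{Our results: The Two Thresholds}
\label{sec:res}
\subsection{Hardness below $\frac23$ with $O(k\log n)$ measurements}
The \textit{randomized exponential time hypothesis} (rETH) says that, for some $c>0$, no randomized algorithm solves 3-SAT on $\nu$ variables in time $O(2^{c\nu})$. We use it in the following form, which combines the isolation lemma of \cite{CIKP} with the sparsification lemma of \cite{IPZ}.

\begin{claim}
\label{claim:eth}
Suppose that for every constant $c$ a randomized algorithm finds, in time $2^{o(\nu)}$, the satisfying assignment of any uniquely satisfiable 3-CNF formula with $\nu$ variables and at most $c\nu$ clauses. Then rETH is false.
\end{claim}

\begin{theorem}[Hardness below two thirds]
\label{thm:main}
Fix a field, a number $\frac12<\delta<\frac23$ and an integer $C\ge2$. Under rETH, no randomized polynomial time algorithm solves $\Rec(\delta,C)$. This remains true for instances with $d=O(\log n)$, $m=O(k\log n)$ and $x\in\{0,\pm1\}^n$.
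\end{theorem}

The proof has three parts.
\begin{itemize}
\item We encode the satisfying assignment as the only solution of a system of polynomial identities.
\item The variable nodes are the candidates for the restriction of that solution to a hyperplane. True candidates overlap in pairs and cancel. We show that small sets of false candidates hardly overlap at all.
\item We hash the overlaps into few checks, and give each variable a further set of checks that reveal nothing.
\end{itemize}

Fix $0<\epsilon<\frac1{10}$ with
\begin{equation}
\label{eq:eps}
\frac23\cdot\frac{(1-\epsilon)^3}{1+2\epsilon}\ge\delta,
\end{equation}
and an even integer $\ell\ge24/\epsilon$. Let $\phi$ be as in Claim \ref{claim:eth}. Every variable occurs in $\phi$, by uniqueness. Repeating literals if necessary, we may assume that each clause has three. Let $h$ be the least integer such that $h^\ell$ is at least the number of literal occurrences, and put
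$$r=3h,\quad p=r^4,\quad\Delta=\ell p/2,\quad k=4\Delta,\quad K=Ck.$$
Let $q$ be a prime between $p^9$ and $2p^9$. The field $\F_q$ is used only to define the graph and is unrelated to the field of the signal. Asymptotic notation refers to $\nu\to\infty$. Note that $r=\Theta(\nu^{1/\ell})$, and that $\Delta$ and $K$ are $\Theta(p)$.

\begin{lemma}[encoding]
\label{lem:enc}
From $\phi$ one can compute in polynomial time the following data.
\begin{enumerate}
\item A space ${\cal V}$ of tuples of $O(1)$ polynomials in $\F_q[X_1,\dots,X_\ell]$. It is defined by a bound, smaller than $r$, on the degree of each component in each variable.
\item Rules assigning to each $F\in{\cal V}$ a list of $O(1)$ \textit{residual} polynomials $R_e[F]$, of degree less than $r$ in each variable.
\end{enumerate}
Exactly one $F^*\in{\cal V}$ has all residuals zero, and the satisfying assignment can be read from it. For each $e$ there is an index $i(e)$ such that, for $j\ne i(e)$, the restriction of $R_e[F]$ to a hyperplane $X_j=u$ is computable in polynomial time from the restriction of $F$.
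\end{lemma}
\begin{IEEEproof}
Fix $H\subset\F_q$ of size $h$, and place the literal occurrences at distinct points of $H^\ell$. Let the permutation $\pi$ of $H^\ell$ cycle through the occurrences of each variable, and let $\tau$ cycle through those of each clause. Both fix the unused points. Let $\chi$ be the indicator of the used points. Let $b$ give at each used point the value that satisfies its literal, and $0$ elsewhere. Satisfying assignments correspond bijectively to functions $w:H^\ell\to\F_q$ with
\begin{gather*}
w(w-\chi)=0,\qquad w-w\circ\pi=0,\\
\prod_{i=0}^2(w\circ\tau^i-b\circ\tau^i)=0.
\end{gather*}

Every permutation of $H^\ell$ is a product of $2\ell-1$ permutations that each change one coordinate, in the order $1,\dots,\ell,\dots,1$. Indeed, K\"onig's edge coloring theorem factors a permutation of $H\times H^{\ell-1}$ into three. The outer two change only the first coordinate, and induction applies to the middle one on each slice.

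Factor $\pi$, $\tau$ and $\tau^2$ in this way, and introduce an unknown function for each intermediate composition. If $\sigma$ changes only coordinate $i$, the relation $w''=w'\circ\sigma$ reads
\begin{equation}
\label{eq:route}
w''-\sum_{u\in H}\chi_u\cdot w'|_{X_i=u}=0,
\end{equation}
where $\chi_u(v)$ indicates that $\sigma(v)_i=u$. We obtain $O(1)$ equations on $H^\ell$, in $O(1)$ unknown functions, with exactly one solution.

Replace every known and unknown function by its interpolating polynomial of degree less than $h$ in each variable. The left side $G_e$ of equation $e$ then has degree less than $3h$ in each variable. Put $Z(X)=\prod_{u\in H}(X-u)$, and divide by $Z(X_1),\dots,Z(X_\ell)$ in turn. This shows that $G_e$ vanishes on $H^\ell$ if and only if
$$R_e:=G_e-\sum_{j=1}^\ell Z(X_j)Q_{e,j}=0$$
for polynomials $Q_{e,j}$ of degree less than $h$ in $X_1,\dots,X_{j-1}$, less than $2h$ in $X_j$, and less than $3h$ in the other variables. These bounds force the $Q_{e,j}$ to be the successive quotients, so they are unique.

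Let $F$ consist of the unknown polynomials and the $Q_{e,j}$. All operations in $R_e$ are pointwise, except the substitution for $X_i$ in (\ref{eq:route}). Take $i(e)=i$ for those equations, and any index for the others.
\end{IEEEproof}

We now choose the hyperplanes. Let $P$ consist of $p$ independent uniform elements of $\F_q$.

\begin{lemma}[few coincidences]
\label{lem:coin}
With probability $1-o(1)$ the elements of $P$ are distinct and the following holds. Let $T$ be any set of at most $K$ univariate polynomials of degree less than $r$, with coefficients in a vector space over $\F_q$. Let $n_u$ count the members of $T$ that agree at $u$ with some other member. Then
$$\sum_{u\in P}n_u\le12r\sqrt K\,|T|.$$
\end{lemma}
\begin{IEEEproof}
Distinctness fails with probability at most $p^2/q$. Say that a set of polynomials \textit{covers} $u$ if two of them agree at $u$. A set of $t\le p$ scalar polynomials covers at most $t^2r\le p^3$ elements of $\F_q$. The probability that, for some $t$, such a set covers $2rt$ of our samples is at most
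$$\sum_{t\ge2}q^{rt}\,(p^4/q)^{2rt}\le\sum_{t\ge2}p^{-rt}=o(1).$$
So assume that any $t$ scalar polynomials cover at most $2rt$ points of $P$. The same then holds for vector coefficients. For $t>p$ this is trivial. For $t\le p$ we have $t^2<q$, so some linear functional on the coefficient space keeps the $t$ polynomials distinct.

Now keep each member of $T$ independently with probability $K^{-1/2}$. There are at least $n_u/3$ disjoint pairs in $T$ that agree at $u$. As $n_u\le K$, the kept set covers $u$ with probability at least $1-e^{-n_u/(3K)}\ge n_u/(6K)$. Taking expectations gives $\sum_un_u/(6K)\le2r|T|/\sqrt K$.
\end{IEEEproof}

Assume from now on that $P$ has this property. Observe that $r\sqrt K=O(r^3)=o(\Delta)$.

\begin{definition}[slots, labels and traces]
A \textit{slot} in direction $j$ is a hyperplane $X_j=u$ with $u\in P$. Its \textit{sign} is $+1$ if $j\le\ell/2$, and $-1$ otherwise. A \textit{label} in this slot is a restriction of a member of ${\cal V}$ to the slot, for which all residuals with $i(e)\ne j$ restrict to zero. Labels in different slots are regarded as distinct. The restriction of $F^*$ is the \textit{true} label, and all others are \textit{false}.

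For each slot $s'$ of the opposite sign, a label $f$ in slot $s$ has the \textit{trace} $(\{s,s'\},f|_{s\cap s'})$. We write ${\cal T}(S)$ for the set of traces of the labels in $S$.
\end{definition}

There are $\Delta$ slots of each sign, so each label has $\Delta$ traces. Two true labels of opposite signs share a trace.

\begin{lemma}[gluing]
\label{lem:glue}
Let $g_1,\dots,g_r$ be labels in distinct slots of direction $j$. Let $g'_1,\dots,g'_r$ be labels in distinct slots of direction $j'\ne j$. If each $g_a$ agrees with each $g'_b$ on the intersection of their slots, then all these labels are true.
\end{lemma}
\begin{IEEEproof}
Let $F$ interpolate the $g_a$, with degree less than $r$ in $X_j$. Its restriction to the slot of $g'_b$ agrees with $g'_b$ at $r$ values of $X_j$, and therefore equals $g'_b$. Thus $F$ is also the interpolant of the $g'_b$ in the variable $X_{j'}$. The first description gives all degree bounds of ${\cal V}$ except those in $X_j$, and the second gives those in $X_j$. So $F\in{\cal V}$.

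For each $e$, one of $j,j'$ differs from $i(e)$. Hence $R_e[F]$ vanishes on $r$ parallel slots, and is zero. It follows that $F=F^*$.
\end{IEEEproof}

\begin{lemma}[isolation of false labels]
\label{lem:false}
For large $\nu$, every nonempty set $S$ of at most $K$ false labels contains a label that shares at most $\epsilon\Delta/2$ traces with the rest of $S$.
\end{lemma}
\begin{IEEEproof}
Suppose not. Consider the pairs $(f,c)$ with $f\in S$ and $c$ a trace of $f$. Call such a pair \textit{crowded} if another label of $S$ in the same slot has trace $c$. Apply Lemma \ref{lem:coin} to the labels of each slot, viewed as polynomials in one opposite direction at a time. This shows that only $o(\Delta)|S|$ pairs are crowded.

Form a graph $\Gamma$ on $S$ by joining two labels if they share a trace that is crowded for neither. A label has at most one neighbor in each slot. If a shared trace of $f$ gives no edge, then it is crowded for $f$, or else $f$ is its only holder on one side and it is crowded on the other. Such pairs number at most twice the crowded ones. So $\Gamma$ has average degree at least $\epsilon\Delta/3$. Since degrees are at most $\Delta$, at least $\epsilon|S|/6$ labels have degree at least $\epsilon\Delta/6$. Call them \textit{rich}.

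Say that $g,g'\in S$ \textit{conflict} if they have the same sign, lie in different directions, and disagree on the intersection of their slots. Their difference there is nonzero and has degree less than $r$ in each variable. A common neighbor in the slot $X_i=u$ forces that difference to vanish at $X_i=u$. So a conflicting pair has at most $\ell r$ common neighbors. There are at most $|S|^2$ conflicting pairs. Hence some rich label $f$ has at most
$$\frac{|S|^2\ell r}{\epsilon|S|/6}=O(pr)$$
conflicting pairs among its neighbors.

The degree of $f$ is at least $\epsilon\ell p/12\ge p+\epsilon\ell p/24$, and each of the $\ell/2$ opposite directions contributes at most $p$. So two directions each contain at least $\epsilon p/12$ neighbors of $f$. Choose $r$ neighbors at random, without replacement, from each of the two. The expected number of conflicts between the two samples is
$$O(r^2\cdot pr/p^2)=O(1/r).$$
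Thus some choice has no conflict. Its labels are true by Lemma \ref{lem:glue}, a contradiction.
\end{IEEEproof}

\begin{lemma}[trace expansion]
\label{lem:trace}
For large $\nu$, if $S$ consists of $s_0$ true and $s_1$ false labels and $|S|\le K$, then
$$|{\cal T}(S)|\ge\Delta\big(s_0/2+(1-\epsilon)s_1\big).$$
\end{lemma}
\begin{IEEEproof}
A trace belongs to at most two true labels, so the true labels supply at least $\Delta s_0/2$ traces. If a false label shares a trace with a true label, it shares that trace with the true label of its own slot. This happens for fewer than $r$ slots in each direction, hence for at most $\ell r\le\epsilon\Delta/2$ traces.

Now remove the false labels one at a time, using Lemma \ref{lem:false}. Each removal deletes at least $(1-\epsilon)\Delta$ traces.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
List all labels by exhaustive search. Their number $n_0$ satisfies
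$$2\Delta\le n_0\le2\Delta\,q^{O(r^{\ell-1})}=2^{O(\nu^{1-1/\ell}\log\nu)}.$$

\textit{Hashing the traces.} Partition the pairs of slots of opposite signs into $\Delta$ perfect matchings, called colors. Each label has one trace of each color. For each color create $M$ \textit{hidden checks}. Attach each of them to each trace of that color, independently with probability $\epsilon/K$. Join a label to all hidden checks attached to its traces. Its expected number of hidden checks is
$$\lambda=\epsilon M\Delta/K=\epsilon M/(4C).$$
Take the least $M$ for which $\lambda\ge100\epsilon^{-2}\ln n_0$.

Let $S$ be a set of at most $K$ labels, with $t_i\le K$ distinct traces of color $i$. The checks of that color are adjacent to $S$ with probability
$$1-(1-\epsilon/K)^{t_i}\ge(1-\epsilon)\epsilon t_i/K,$$
and these events are independent over all hidden checks. So the expected number of hidden neighbors of $S$ is at least $(1-\epsilon)\lambda|{\cal T}(S)|/\Delta$. By Lemma \ref{lem:trace} this is at least $\lambda|S|/4$. Chernoff's bound shows that the number falls below $1-\epsilon$ times its mean with probability at most $e^{-\epsilon^2\lambda|S|/8}\le n_0^{-12|S|}$. Likewise a given label has more than $(1+\epsilon)\lambda$ hidden checks with probability at most $n_0^{-30}$.

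Therefore, with probability $1-o(1)$, no label has more than $(1+\epsilon)\lambda$ hidden checks, and every $S$ as in Lemma \ref{lem:trace} has at least
\begin{equation}
\label{eq:hidden}
(1-\epsilon)^3\lambda\,(s_0/2+s_1)
\end{equation}
hidden neighbors. Assume both.

\textit{The graph.} Take two disjoint copies of the labels and hidden checks, and put $a=\lceil(1+\epsilon)\lambda/2\rceil$. We add two kinds of checks.
\begin{itemize}
\item Each slot gets $2a$ \textit{padding checks}, common to both copies. A label with $t$ hidden checks is joined to the first $2a-t$ padding checks of its slot.
\item Each slot in each copy gets $a$ \textit{anchor checks}. They are joined to all labels of that slot in that copy.
\end{itemize}
The resulting graph $A$ has $n=2n_0$ variable nodes, all of degree $d=3a=O(\log n)$. It has $m=O(\Delta(M+a))=O(k\log n)$ checks.

\textit{Expansion.} Let $S$ lie in one copy, with $|S|\le K$. Its true labels occupy distinct slots, so it has at least $as_0\ge\lambda s_0/2$ anchor neighbors. Together with (\ref{eq:hidden}) this gives at least $(1-\epsilon)^3\lambda|S|$ hidden and anchor neighbors. The copies share no such checks, so the same bound holds for sets that meet both. Since $d\le\frac32(1+2\epsilon)\lambda$, inequality (\ref{eq:eps}) shows that $A$ is a $(Ck,\delta)$ expander.

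\textit{The signal.} Let $x$ vanish on false labels. On a true label let it equal the sign of the slot in the first copy, and the opposite sign in the second. Then $\|x\|_0=4\Delta=k$.

Each color matches the true labels of a copy in pairs with equal traces and opposite signs. So $Ax$ vanishes on the hidden checks. On the padding checks the two copies cancel. On an anchor check $Ax$ is the known sign of its slot and copy. We can therefore write down $y=Ax$ without knowing $x$.

A polynomial time algorithm for $\Rec(\delta,C)$ now returns $x$ in time $2^{o(\nu)}$. The support of $x$ consists of the true labels. Interpolation gives $F^*$, and hence the satisfying assignment. By Claim \ref{claim:eth} this contradicts rETH.
\end{IEEEproof}

\textbf{Remark:} The value $\frac23$ balances two kinds of sets. If a fraction $\theta$ of the checks of a variable are anchors, the true labels expand by $(1+\theta)/2$, while many false labels in one slot expand by about $1-\theta$. The two agree at $\theta=\frac13$.

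\textbf{Remark:} By (\ref{eq:l1}) the hard matrices satisfy RIP-1 of order $Ck$, with distortion arbitrarily close to $3$. So under rETH the Euclidean principle recalled in the introduction has no analogue for the $\ell_1$ norm, whatever algorithm is used.

\subsection{Linear time recovery above $\frac12$ at bounded degree}
The anchors above have very large degree. We now show that large degrees are essential. Given an estimate $\hat x$, call the entries of $y-A\hat x$ the \textit{gaps}, as in \cite{XH}.

\begin{theorem}[Recovery above one half]
\label{thm:half}
For every $\delta>\frac12$ there is an integer $t$ with the following property. Let $A$ be a $(K,\delta)$ expander whose checks have degree at most $D$, and let $k\le K/(2(dD)^t)$. Then Algorithm \ref{alg} recovers every $k$-sparse $x$, over any field. For fixed $\delta,d,D$ it uses $O(k)$ operations once the nonzero measurements have been listed.
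\end{theorem}

Choose positive integers $a,b$ with $\frac12<a/b\le\delta$, and put $\rho=(b-a)/a<1$. Choose $\eta>0$ and then $t\ge1$ so that
$$\eta\Big(3+\frac4{1-\rho}\Big)\le\frac\beta2,\qquad(1-\beta)^t\le\eta,\qquad\rho^t\le\eta.$$

\begin{algorithm}
\caption{Recovery for $\delta>\frac12$}
\label{alg}
\begin{algorithmic}[1]
\STATE Set $\hat x=0$.
\STATE If all gaps are zero, output $\hat x$.
\STATE Let $L_1$ be the set of variables adjacent to a nonzero gap. Put $L_{i+1}=N(N(L_i))$ for $1\le i<t$.
\STATE Give each variable of $L_t$ tokens numbered $1,\dots,ad$. Place tokens on checks adjacent to their owners, at most $b$ on each check, leaving at most a fraction $\eta/(ad(dD)^t)$ unplaced. Let $L$ consist of the variables whose tokens are all placed.
\STATE For each sequence $\theta\in\{1,\dots,ad\}^t$, start from $\hat x$ and run $t$ rounds. In round $i$ all $v\in L$ simultaneously add to $\hat x_v$ the gap at the check holding their token $\theta_i$.
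\STATE Replace $\hat x$ by an outcome with the fewest nonzero gaps, and return to step 2.
\end{algorithmic}
\end{algorithm}

Consider one pass. Let $E$ be the support of $x-\hat x$ at its start, and assume $|E|\le k$. Then $|L_t|\le(dD)^t|E|$, so $|E\cup L_t|\le K$.

\begin{lemma}[capture]
\label{lem:cap}
Step 4 can be done in $O(|E|)$ operations, and $|E\setminus L|\le2\eta|E|$.
\end{lemma}
\begin{IEEEproof}
Put $L_0=\emptyset$ and $E_i=E\setminus L_i$. A unique neighbor of $E_i$ has a nonzero gap or a neighbor in $L_i$. Either way all its neighbors lie in $L_{i+1}$. At least $\beta|E_i|$ members of $E_i$ touch a unique neighbor. So $|E_{i+1}|\le(1-\beta)|E_i|$, and $|E_t|\le\eta|E|$.

Every $S\subseteq L_t$ has $b|N(S)|\ge ad|S|$, so by Hall's theorem all tokens can be placed. A constant number of phases of the Hopcroft--Karp algorithm \cite{HK} finds, in linear time, a matching within any fixed fraction of the maximum. This carries out step 4. At most $\eta|E|$ tokens remain unplaced, so $|L_t\setminus L|\le\eta|E|$.
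\end{IEEEproof}

\begin{lemma}[contraction]
\label{lem:con}
Suppose $s$ entries in $L$ are wrong before a round, and its token number is chosen uniformly. Then in expectation at most $\rho s+2|E\setminus L|$ entries in $L$ are wrong after it.
\end{lemma}
\begin{IEEEproof}
After the update, $v\in L$ can be wrong only if its chosen check had another wrong neighbor $u$. The checks of $u$ hold at most $bd$ tokens. If $u\in L$, then $ad$ of these are its own, so in expectation $u$ spoils at most $(b-a)d/(ad)=\rho$ variables. If $u\notin L$, it spoils at most $b/a<2$. Entries outside $L$ do not change during the pass.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:half}]
For a uniformly random $\theta$, Lemmas \ref{lem:cap} and \ref{lem:con} bound the expected number of wrong entries after $t$ rounds by
$$\rho^t|E|+\Big(1+\frac2{1-\rho}\Big)2\eta|E|\le\frac\beta2|E|.$$
So some outcome has at most $\beta d|E|/2$ nonzero gaps. The error of every outcome is supported in $E\cup L$, so (\ref{eq:l0}) applies to it. Hence the selected outcome has at most $|E|/2$ wrong entries. A pass touches $O(|E|)$ nodes, and the costs form a geometric series.
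\end{IEEEproof}

In a binary \textit{Tanner code} each check requires its neighbors to form a word of a linear inner code of distance $d_0\ge2$. Parity checks are the case $d_0=2$.

\begin{corollary}
\label{cor:tanner}
Fix $\alpha>0$, degrees $d$ and $D$, and $\delta>1/d_0$. Binary Tanner codes on $(\alpha n,\delta)$ expanders with these degrees can be decoded from $\Omega(n)$ errors in deterministic time $O(n)$.
\end{corollary}
\begin{IEEEproof}
Read ``violated check'' for ``nonzero gap''. In place of unique neighbors use the checks with between $1$ and $d_0-1$ neighbors in the set. Edge counting gives at least $\beta d|S|$ of these, where now $\beta=(\delta d_0-1)/(d_0-1)$. Thus (\ref{eq:l0}) and Lemma \ref{lem:cap} remain valid.

Change the update as follows. At the chosen check of $v$, let $w$ be the least weight of a local error pattern that has the observed syndrome and vanishes at $v$. Put $w=\infty$ if there is none. Flip $v$ if $\theta'\le w$, where $\theta'$ is uniform in $\{1,\dots,d_0-1\}$ and is common to the round.

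Suppose the check has $j$ wrong neighbors besides $v$. If $v$ is right then $w\le j$. If $v$ is wrong then $w+j+1\ge d_0$. In both cases $v$ ends up wrong with probability at most $j/(d_0-1)$. Taking $1/d_0<a/b\le\delta$, Lemma \ref{lem:con} holds with $\rho=(b-a)/(a(d_0-1))<1$. Step 5 now enumerates the values of $\theta'$ as well.
\end{IEEEproof}

\subsection{Comparison with earlier algorithms and reductions}
For expander codes of constant degree $d$, the weakest sufficient condition we know of is $\delta>\frac23-\frac1{6d}$ \cite{Vid}. For Tanner codes, Cheng, Ouyang, Shangguan and Shen \cite{COSS} showed that $\delta d_0>3$ suffices and that $\delta d_0>1$ is necessary. Zhou and Guo \cite{ZG} reached $\delta d_0>2$. Corollary \ref{cor:tanner} closes this gap, at the price of a small decoding radius. Assigning checks to variables by a matching comes from the analysis in \cite{FMSSW}. Randomized flipping and the search over short sequences of choices appear in \cite{COSS}. The gain here comes from following a single assigned check in each round, where a majority vote would lose a factor of two.

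We know of no earlier hardness result for recovery under an expansion promise. The reduction borrows several tools. Arithmetization by routing and by vanishing polynomials is standard in short proof systems \cite{PS,BS}. The count of conflicting pairs adapts the argument of Raz and Safra \cite{RS}, which was applied to axis-parallel tests in \cite{CMS}. Subexponential reductions to dense constraint problems go back to \cite{AIM}. Lemma \ref{lem:coin} uses the subsampling idea of Lund and Potukuchi \cite{LP}. Those works do not supply the property needed here, that \textit{every} set of at most $Ck$ false labels expands almost losslessly, however the labels are distributed among the slots.

\section{Approximately sparse signals and noisy measurements}
\label{sec:robust}
Any guarantee that bounds the error by a multiple of the distance to the nearest $k$-sparse signal includes exact recovery. So Theorem \ref{thm:main} applies to robust algorithms too. At bounded degree the threshold for robust recovery is again $\frac12$. Let $\sigma_k(x)$ be the $\ell_1$ distance from $x\in\mathbb{R}^n$ to the set of $k$-sparse vectors.

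\begin{theorem}[Robust recovery]
Let $A$ be a $(K,\delta)$ expander with $\delta>\frac12$ and check degrees at most $D$. Let $t$ be an integer with $(2\delta)^t\ge3$, and let $k\le K/(dD)^t$. Suppose $\|y-Ax\|_1\le\xi$, and let $\hat x$ minimize $\|\hat x\|_1$ subject to $\|y-A\hat x\|_1\le\xi$. Then
$$\|x-\hat x\|_1\le6\sigma_k(x)+\frac{12\xi}{\beta d}.$$
\end{theorem}
\begin{IEEEproof}
Put $z=\hat x-x$, so that $\|Az\|_1\le2\xi$. Let $L_0$ index the $k$ largest entries of $x$ in absolute value, let $L_{i+1}=N(N(L_i))$, and put $u_i=\|z_{L_i}\|_1$. On $N(L_i)$ the vectors $Az$ and $Az_{L_{i+1}}$ agree. Hence for $i<t$, (\ref{eq:l1}) gives
$$\beta d\,u_i\le\|Az_{L_i}\|_1\le2\xi+d\,(u_{i+1}-u_i).$$
Iterating, and using $1+\beta=2\delta$, we get
$$u_0\le\frac13\|z\|_1+\frac{2\xi}{\beta d}.$$
Finally $\|\hat x\|_1\le\|x\|_1$ implies $\|z\|_1\le2u_0+2\sigma_k(x)$. The last two inequalities give the result.
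\end{IEEEproof}

\section{Conclusion}
\label{sec:conc}
Expansion above $\frac12$ determines a sparse signal. Finding it efficiently requires $\frac23$ in the unbalanced graphs of compressed sensing, and no additional expansion at bounded degree. Table \ref{table} summarizes the picture.

The results have limits. Theorem \ref{thm:main} assumes rETH, and its reduction is subexponential rather than polynomial. We prove NP-hardness only for general binary matrices, in Theorem \ref{thm:bdd}. Whether recovery from expanders below $\frac23$ is NP-hard remains open, as does the single value $\delta=\frac23$. Both hardness results concern worst-case matrices, and do not exclude fast algorithms for particular families.

\begin{table}[!t]
\caption{Expansion and the complexity of recovery}
\label{table}
\centering
\footnotesize
\begin{tabular}{|c|c|c|c|}
\hline
Result & $\delta$ & Check degree & Recovery\\
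\hline
\cite{JXHC} & $>3/4$ & any & $O(k)$ iterations\\
\cite{Vid} & $>2/3$ & any & polynomial time\\
Theorem \ref{thm:main} & $<2/3$ & any & hard under rETH\\
Theorem \ref{thm:half} & $>1/2$ & bounded & $O(k)$ operations\\
Folklore & $\le1/2$ & any & not unique\\
\hline
\end{tabular}
\end{table}

\end{document}
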